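\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
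\newcommand{\cX}{\mathcal X}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Ch}{\on{Ch}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Res}{\on{Res}}
\newcommand{\Perv}{\on{Perv}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\hc}{\on{hc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title[Elliptic character sheaves and $p$-adic groups]{Elliptic character sheaves and modular representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that elliptic character sheaves are the limit of the depth zero representation theory of a $p$-adic group as the residue cardinality $q$ tends to $1$. Let $G$ be split, almost simple and simply connected, and take coefficients in $\overline\F_\ell$ for any prime $\ell$. On objects of bounded Loewy length with parameter of bounded order, we construct an equivalence between nilpotent perverse sheaves on the stack of semistable $G$-bundles over a complex elliptic curve and smooth depth zero representations of $G(F)$. It holds for every local field $F$ whose residue cardinality satisfies an explicit congruence, and every nilpotent perverse sheaf arises in this way. We also prove that the category of unipotent mod $\ell$ representations of $G(F)$ is $\ell$-adically locally constant in $q$, across different residue characteristics.
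\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a split, almost simple, simply connected group over $\Z$, with maximal torus $T$, coweight lattice $\Lambda$ and Weyl group $W$. Write $r$ for its rank and $d$ for the number of positive roots. Fix a prime $\ell$. All sheaves and representations have coefficients in $k=\overline\F_\ell$.

\subsection{Elliptic setting}
Let $E=\C/(\Z+\tau\Z)$, and let $\cG_E$ be the stack of semistable $G$-bundles on $E$. Ben-Zvi and Nadler \cite{BN} proved that the stack of degree zero Borel bundles is small over $\cG_E$. They deduced a Springer correspondence for the group $(\Lambda\otimes\pi_1E)\rtimes W$. The resulting sheaves lie in the abelian category
$$
\Ch(E)=\Perv_\cN(\cG_E)
$$
of perverse sheaves with nilpotent singular support. They proposed nilpotent sheaves on the moduli of bundles over $E$ as the character sheaves of the loop group, and predicted that these would shed light on depth zero representations of $p$-adic groups.

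\subsection{Arithmetic setting}
Let $F$ be a nonarchimedean local field with residue field $\F_q$ of characteristic $p\neq\ell$. Let $\Rep(G(F))$ be the category of smooth representations of depth zero.

The case of a torus suggests a direct comparison. Local systems on the stack of degree zero $T$-bundles are representations of $\Lambda\otimes\Z^2$. Depth zero representations of $T(F)$ are representations of $\Lambda\otimes(\F_q^\times\times\Z)$. These groups are different, but they share the quotient $\Lambda\otimes(\Z/N)^2$ when $q\equiv1\bmod N$.

\subsection{Elliptic character sheaves as representations}
We prove that the same thing happens for $G$. Character sheaves are usually related to representations through their trace functions. Here we obtain an equivalence between the sheaves and the representations themselves.

For $m$ prime to $\ell$, let $\Ch_m(E)$ be the Serre subcategory of sheaves whose central character along the cycle $\R/\Z\subset E$ has order dividing $m$. Let $\Rep_m(G(F))$ be the Serre subcategory of representations whose inertial parameter has order dividing $m$. Precise definitions are in Section~\ref{sect main}. The case $m=1$ gives the unipotent objects, and every object of $\Ch(E)$ lies in some $\Ch_m(E)$. A superscript $\le j$ denotes the objects of finite length and Loewy length at most $j$. Put
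$$
N(m,b)=\gcd(2,m\ell)\,m\ell^b .
$$

\begin{thm}\label{intro A}
Suppose that $q\equiv1\bmod N(m,b)$ and $\ell^b>2drj+16(d+1)$. Then there is an exact equivalence
$$
\Ch_m(E)^{\le j}\;\simeq\;\Rep_m(G(F))^{\le j}.
$$
\end{thm}

There is no condition on $\ell$, and cuspidal objects are included. The generic rank of a sheaf equals the dimension of the pro-$p$ Iwahori invariants of the corresponding representation. By the smallness theorem of \cite{BN}, the simple subobjects of elliptic Grothendieck--Springer sheaves have full support. They therefore correspond to irreducible representations with nonzero pro-$p$ Iwahori invariants.

\begin{example}
Take $G=SL_2$, $\ell=2$, $m=1$ and $q\equiv1\bmod128$. The principal $2$-block of $SL_2(\F_q)$ has two cuspidal simple modules, of dimension $(q-1)/2$. Compact induction from the two maximal parahorics gives four cuspidal representations of $SL_2(F)$. On the other side, the map from $\cG_E$ to its coarse moduli space $\mathbf P^1$ has four special fibers. Each is the adjoint quotient of the nilpotent cone. The four representations correspond to the intersection complexes of these four fibers.
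\end{example}

The torus shows why a bound on the Loewy length is needed at $q=1$. Near the residue cardinality of an actual local field, no bound is needed.

\begin{thm}\label{intro B}
Given $F$, and $m$ prime to $p\ell$, there is an integer $b$ with the following property. For every local field $F'$ with residue cardinality $q'\equiv q\bmod N(m,b)$, there is an equivalence
$$
\Rep_m(G(F))\simeq\Rep_m(G(F')).
$$
In particular, $G(\Q_p)$ and $G(\Q_{p'})$ have equivalent categories of unipotent mod $\ell$ representations whenever the prime $p'$ is $\ell$-adically close enough to $p$.
\end{thm}

\begin{remark}
The category $\Ch(E)$ does not depend on the choice of $\tau$ presenting $E$, but the equivalences do. Changing $\tau$ by an element of $SL_2(\Z)$ thus gives a symmetry of the limit of the categories $\Rep_m(G(F))^{\le j}$. For a torus, this symmetry mixes inertia with Frobenius.
\end{remark}

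\begin{remark}
We treat abelian categories and the semistable locus only. We make no claim about derived categories, unstable bundles or inner forms. We also do not prove that a given Grothendieck--Springer sheaf goes to a specified principal series representation.
\end{remark}

\subsubsection{Outline of the argument}
Both categories are glued from reductive groups $L_J$ indexed by the faces of an alcove. The pieces are character sheaves on $L_J$ in one case, and representations of $L_J(\F_q)$ in the other. We identify both diagrams of pieces with diagrams of twisted traces on the same monoidal categories of tilting sheaves. The twist is trivial for $E$, and is an automorphism $\gamma_F$ of the field $\C$ for $F$. We then show that an automorphism fixing many roots of unity acts trivially on tilting sheaves, to high order in the monodromy. To that order, the two diagrams are equal.

\subsubsection{Earlier work}
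The gluing on the elliptic side is due to Li and Nadler \cite{LN}. We quote their geometric theorem and derive the consequence for sheaves with our coefficients. The gluing on the $p$-adic side is due to Meyer and Solleveld \cite{MS} and Lanard \cite{La}, following work of Wang for $GL_n$.

The description of character sheaves and of representations of finite reductive groups as centers or traces of Hecke categories goes back to \cite{BN2,BFO,Lu}. See also \cite{BITV}, and see Eteve \cite{E1} and Zhu \cite{Z} for modular coefficients. Theorem~\ref{trace thm} is an abelian form of that description. We give a proof because we need it in both settings at once, compatibly with parabolic restriction. The vanishing in Proposition~\ref{vanishing} is due to Eteve \cite{E2} and Zhu for finite groups. For character sheaves it is a form of the exactness of the Harish-Chandra transform studied in \cite{BFO,CYD,GIT}.

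The closest precedent for continuity in $q$ is Eteve's recent paper \cite{E3}. It places the unipotent representations of \emph{finite} reductive groups in a family over $\Z_\ell^\times$, and proves local constancy mod $\ell$ by a finite presentation argument. Theorem~\ref{intro B} is a counterpart for $p$-adic groups. Our continuity statement, Proposition~\ref{galois}, is effective and holds for all faces of the alcove at once. The view of $G(\F_q)$ with $q$ near $1$ as an approximation to the adjoint quotient is familiar in homotopy theory \cite{GL}. For $p$-adic $GL_n$, the case $q\equiv1\bmod\ell$ with $\ell>n$ was studied by Vign\'eras \cite[Appendix B]{CHT}. We know of no earlier equivalence between elliptic character sheaves and representations of a $p$-adic group.

\section{Main statements}\label{sect main}

Let $S$ be the set of simple affine roots, identified with the simple affine reflections. Proper subsets $J\subset S$ index the faces of the fundamental alcove. Let $L_J\subset G$ be the split reductive subgroup containing $T$ whose simple roots are the gradients of the elements of $J$. If $J'\subset J$, then $L_{J'}$ is a standard Levi subgroup of $L_J$. Let $P_J\subset G(F)$ be the standard parahoric and $P_J^+$ its pro-$p$ radical. A uniformizer gives compatible isomorphisms $P_J/P_J^+\simeq L_J(\F_q)$.

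Let $L$ be one of the groups $L_J$, with standard Borel subgroup $B=TU$ and Weyl group $W_L$. Put $d_L=\dim U\le d$. We consider two settings in parallel.
\begin{itemize}
\item[(I)] The ground field is $\C$, and $\sigma:L\to L$ is the identity.
\item[(II)] The ground field is $\overline\F_p$, and $\sigma:L\to L$ is the $q$-Frobenius.
\end{itemize}
Let $\rho:L\to\cX_L$ be the stack quotient by the action $h\cdot g=\sigma(h)gh^{-1}$. The stack $\cX_L$ is smooth of dimension zero.

In setting (I), let $\cA(L)$ be the category of perverse sheaves on $\cX_L$ with nilpotent singular support. In setting (II), let $\cA(L)$ consist of all perverse sheaves on $\cX_L$. By Lang's theorem, these are the finite-dimensional representations of $L(\F_q)$. We write $\cA^{\mathrm I}$ or $\cA^{\mathrm{II}}$ when the setting matters.

A standard parabolic $P\subset L$ with Levi $L'$ gives maps and a restriction functor
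$$
\cX_L\xleftarrow{\ \mu\ }\cX_P\xrightarrow{\ \nu\ }\cX_{L'},\qquad \Res=\nu_!\mu^* .
$$
In setting (II), $\Res$ takes coinvariants, or equivalently invariants, under the unipotent radical of $P(\F_q)$. In both settings it sends $\cA(L)$ to $\cA(L')$, by Lemma~\ref{res}. Limits over $J$ are always $2$-limits along restriction functors. An object of such a limit is a family $(\cF_J)$ with transitive isomorphisms $\Res\cF_J\simeq\cF_{J'}$.

\begin{prop}\label{gluing}
(1) There is an equivalence $\Ch(E)\simeq\lim_J\cA^{\mathrm I}(L_J)$, written $\cF\mapsto(\cF_J)$. The rank of the local system $\cF_\emptyset$ is the generic rank of $\cF$.

(2) The functor $V\mapsto(V^{P_J^+})$ is an equivalence $\Rep(G(F))\simeq\lim_J\on{Ind}\cA^{\mathrm{II}}(L_J)$. It identifies the objects of finite length with $\lim_J\cA^{\mathrm{II}}(L_J)$.
\end{prop}

Let $\Av$ be the $!$-averaging functor on $L$. It is left adjoint to the inclusion of the complexes that are equivariant for left and right translation by $U$. The horocycle transform is $\hc=\Av\circ\rho^*$. Because $\rho^*\cF$ is equivariant under twisted conjugation, it suffices to average on one side. Thus
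\begin{equation}\label{stalk}
(\hc\cF)_g=R\Gamma_c(gU,\rho^*\cF)[2d_L].
\end{equation}

Let $m$ be prime to $\ell$ and invertible in the ground field. Put
$$
\Pi=\varprojlim_aT[m\ell^a],
$$
a quotient of the \'etale fundamental group of $T$. A lift $\dot w$ of $w\in W_L$ gives a projection $BwB\to T$, $u\dot wtu'\mapsto t$. Let $\cH_m(L)\subset D^b_c(L)$ consist of the complexes whose cohomology sheaves on each Bruhat cell are pulled back from local systems on $T$ with monodromy factoring through $\Pi$.

\begin{defn}
Let $\cA_m(L)$ consist of the objects $\cF\in\cA(L)$ with $\hc\cF\in\cH_m(L)$. Using Proposition~\ref{gluing}, set
$$
\Ch_m(E)=\lim_J\cA^{\mathrm I}_m(L_J),\qquad
\Rep_m(G(F))=\lim_J\on{Ind}\cA^{\mathrm{II}}_m(L_J).
$$
\end{defn}

Lemmas~\ref{res} and \ref{serre} show that the $\cA_m(L)$ are Serre subcategories which exhaust $\cA(L)$. In setting (I), the definition is the usual condition on the central character of a character sheaf. In setting (II), Lemma~\ref{serre} identifies $\cA_m(L)$ with the sum of the Brou\'e--Michel series \cite{BM} attached to semisimple elements of order dividing $m$. In particular, $\Rep_1(G(F))$ is the usual category of unipotent representations.

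\begin{thm}\label{main thm}
Suppose that $q\equiv1\bmod N(m,b)$ and $\ell^b>2drj+16(d+1)$.

(1) There is a $k$-linear equivalence $\Ch_m(E)^{\le j}\simeq\Rep_m(G(F))^{\le j}$ which preserves and reflects short exact sequences.

(2) If $\cF$ corresponds to $V$, then for every $J$ the perverse sheaf $\cF_J$ and the $L_J(\F_q)$-module $V^{P_J^+}$ have the same length. In particular, the generic rank of $\cF$ is $\dim V^{P_\emptyset^+}$.
\end{thm}

\begin{corollary}\label{main cor}
(1) Suppose that $q\equiv1\bmod N(m,b)$ and $\ell^b>4dr+16(d+1)$. Then the simple objects of $\Ch_m(E)$ and $\Rep_m(G(F))$ are in bijection, and corresponding pairs of simple objects have isomorphic $\on{Ext}^1$ groups.

(2) Any finite collection of objects of $\Ch(E)$, with all morphisms between them, is realized by smooth representations of $G(\Q_p)$ for infinitely many primes $p$.
\end{corollary}

These statements and Theorem~\ref{intro B} are proved in Section~\ref{sect proofs}. Section~\ref{sect prelim} sets up the tilting sheaves used there.

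\section{Monodromic reminders}\label{sect prelim}

Over a field, most of this section is standard \cite{BY,E1,Z}. We use cofree rather than free monodromic sheaves, and we keep track of the base ring. The constructions apply to any split reductive group, in particular to powers of $L$.

Let $\breve\Z_p$ be the ring of Witt vectors of $\overline\F_p$. Identify an algebraic closure of its fraction field with $\C$. We work with \'etale sheaves over a ring $O$ which is one of $\overline\F_p$, $\breve\Z_p$ and $\C$, with $m\ell$ invertible in $O$. The maps $\overline\F_p\leftarrow\breve\Z_p\to\C$ identify the three versions of $\Pi$.

Fix a generator $\zeta$ of $\varprojlim\mu_{m\ell^a}$, and write $e^\lambda=\lambda(\zeta)\in\Pi$ for $\lambda\in\Lambda$. The ring
$$
R=\varprojlim_ak\bigl[T[m\ell^a]\bigr]
$$
is a finite product of power series rings in $r$ variables. Its Jacobson radical $\fr$ is generated by the elements $e^{m\lambda}-1$, with $\lambda$ running over a basis of $\Lambda$. If $\lambda\ne0$, then $e^\lambda-1$ is not a zero divisor.

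Let $\eps=\varinjlim_a[m\ell^a]_*k$, a sheaf on $T$ defined over $\Z[1/m\ell]$. Over $O$, it corresponds to the module of locally constant functions on $\Pi$. Since $R\Gamma(T,\eps)=k$, a sheaf $\cL$ attached to a discrete $\Pi$-module satisfies
$$
R\Gamma(T,\cL\otimes\eps)=\cL_1,\qquad R\Hom(\cL,\eps)=\cL_1^*.
$$
In particular $R\Hom(\eps,\eps)=R$.

For $\dot w\in N_L(T)(\Z)$, let $\eps_{\dot w}$ be the pullback of $\eps$ to the cell $j_w:BwB\to L$. Write $|w|$ for the length of $w$, and put
$$
\Delta_{\dot w}=j_{w!}\eps_{\dot w}[|w|],\qquad\nabla_{\dot w}=j_{w*}\eps_{\dot w}[|w|],\qquad\one=\Delta_1=\nabla_1 .
$$
We omit the dot when only the isomorphism class matters. By adjunction,
\begin{equation}\label{orth}
R\Hom(\Delta_v,\nabla_w)=\begin{cases}R&v=w,\\0&v\ne w.\end{cases}
\end{equation}
Let $\cD$ be the thick subcategory generated by the $\Delta_w$. When $O$ is a field, Koszul resolutions show that $\cH_m(L)$ is the subcategory of constructible objects of $\cD$.

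Call a complex on the total space of a $B$-torsor \emph{monodromic} if it can be built from sheaves that are $B$-equivariant against rank one Kummer sheaves. Here we allow shifts, cones, summands and filtered colimits of sheaves.

\begin{lemma}\label{torsor}
Let $f:Y\to Y'$ be a $B$-torsor. On monodromic complexes, $f_*$ commutes with base change, with tensoring by complexes from $Y'$, and with $!$-pushforward in Cartesian squares of $B$-torsors. If $O$ is a field, then $f_*\simeq f_![2d_L+r]$ on such complexes.
\end{lemma}

\begin{proof}
Locally on $Y'$, a generator has the form $K\boxtimes\cL$ with $\cL$ a Kummer sheaf on $B$. Its pushforward is $K\otimes R\Gamma(B,\cL)$, since $B$ is a product of copies of $\mathbf A^1$ and $\mathbf G_m$ and $\cL$ is tame. This gives the first assertions.

For the last one, the quotient by $U$ contributes the shift $2d_L$. For a $\mathbf G_m$-torsor, let $i$ be the zero section of the associated line bundle and $j$ its complement. By contraction, $f_*=i^*j_*=i^!j_![1]=f_![1]$ on monodromic complexes.
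\end{proof}

Define $X\star Y=\on{mult}_*(X\boxtimes Y)$. Multiplication is the $B$-torsor $L\times L\to L\times^BL$ followed by a proper map. So Lemma~\ref{torsor} applies to convolution in $\cD$, which in particular commutes with change of $O$. The object $\one$ is a unit.

There are canonical isomorphisms
\begin{equation}\label{braid}
\begin{gathered}
\Delta_{\dot v}\star\Delta_{\dot w}\simeq\Delta_{\dot v\dot w},\qquad\nabla_{\dot v}\star\nabla_{\dot w}\simeq\nabla_{\dot v\dot w}\qquad\text{if }|vw|=|v|+|w|,\\
\Delta_{\dot s^{-1}}\star\nabla_{\dot s}\simeq\one(-1)\simeq\nabla_{\dot s}\star\Delta_{\dot s^{-1}}\qquad\text{if $s$ is simple}.
\end{gathered}
\end{equation}
The first line comes from $BvB\times^BBwB\simeq BvwB$. In the second line one integrates over projective lines. Above the open cell, the integrand is a tame local system on $\mathbf G_m$, extended by $!$ at one end and by $*$ at the other, so the integral vanishes. Above $B$, the integral is $\eps\otimes R\Gamma_c(\mathbf A^1,k)[2]$. Being canonical, these isomorphisms commute with automorphisms of $O$.

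We make $\cD$ an $R$-linear category by $a\cdot f=a\star f$, for $a\in R=\End(\one)$. Note that $\id_{\Delta_w}\star a=w(a)\star\id_{\Delta_w}$.

Let $s$ be a simple reflection with root $\alpha$. Let $\dot s$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the corresponding map from $SL_2$. The element $\delta_s=e^{\alpha^\vee}-1$ acts surjectively on the sheaf $\one$. Its kernel $\one^s$ is defined over $\Z[1/m\ell]$.

In the coordinates $u_{-\alpha}(c)tu$ near $B$, the sheaf $\eps_{\dot s}$ is the pullback of $\eps$ under $(c,tu)\mapsto\alpha^\vee(c)t$. So it is tame along $B$, its inertia invariants are $\one^s$, and its inertia coinvariants vanish. This gives a triangle
\begin{equation}\label{rank one}
\one^s\to\Delta_{\dot s}\to\nabla_{\dot s}
\end{equation}
over $\Z[1/m\ell]$, compatible with base change. It follows from \eqref{braid} and \eqref{rank one} that $\cD$ is closed under convolution, and that the $\Delta_w$ and $\nabla_w$ are invertible objects of $\cD$.

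Over $\Z[1/m\ell]$, define
$$
\Xi_s=\on{Cone}(\one^s\to\Delta_{\dot s}\oplus\one).
$$
Over $O$ we have $\one/\one^s\simeq\one$, so there are triangles
\begin{equation}\label{tilt}
\Delta_s\to\Xi_s\to\one,\qquad\one\to\Xi_s\to\nabla_s .
\end{equation}
For a word $\bs=(s_1,\dots,s_t)$, put $\Xi_\bs=\Xi_{s_1}\star\dots\star\Xi_{s_t}$. Let $\cT_J$ be the strict monoidal category whose objects are the words in $J$, with morphism spaces $\Hom(\Xi_\bs,\Xi_\bt)$ computed on $L_J$.

For $J'\subset J$, let $\iota$ be pullback from $L_{J'}$ to the standard parabolic, followed by pushforward to $L_J$. This functor is fully faithful and monoidal. We choose the cone $\Xi_s$ on $L_{\{s\}}$ and transport it by $\iota$. Then $\cT_{J'}$ is a full monoidal subcategory of $\cT_J$.

\begin{lemma}\label{specialization}
The categories $\cT_J$ over $\overline\F_p$, $\breve\Z_p$ and $\C$ are identified by base change.
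\end{lemma}

\begin{proof}
We show that base change from $\breve\Z_p$ is fully faithful on $\cD$. It suffices to consider $R\Hom(X,\Delta_w)=R\Hom(X\star\Delta_w^{-1},\one)$. This reduces to $R\Hom(\Delta_v,\one)$, which is independent of $O$ by \eqref{orth}.
\end{proof}

Since $\Xi_s$ is defined over $\Z[1/m\ell]$, the group $\on{Aut}(O)$ acts on $\cT_J$. It acts by $k$-linear strict monoidal automorphisms that fix every object, compatibly with $J'\subset J$.

Let $\gamma_F\in\on{Aut}(\C)$ extend the automorphism of $\breve\Z_p$ that lifts $x\mapsto x^q$. It raises roots of unity of order prime to $p$ to the power $q$. Absolute Frobenius acts trivially on \'etale topoi, so in setting (II) the functor $\sigma_*$ is canonically base change along $x\mapsto x^q$. Thus, under Lemma~\ref{specialization}, $\sigma_*$ acts on $\cT_J$ as $\gamma_F$.

From now on $O$ is a field. Fix a reduced word $\underline w$ for each $w\in W_L$.

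\begin{lemma}\label{tilting}
(1) Each $\Xi_\bs$ is an iterated extension of objects $\Delta_w$, and also of objects $\nabla_w$. Hence $R\Hom(\Xi_\bs,\Xi_\bt)$ is a finite free $R$-module in degree zero.

(2) Every morphism of $\cT_J$ is obtained from morphisms between words of length at most $d+1$ by sums, composition and convolution.

(3) There is a bounded $t$-structure on $\cH_m(L)$ whose heart consists of the objects $A$ with $\Hom^i(A,\Xi_\bs)=0$ for all $\bs$ and all $i\ne0$. The functor $A\mapsto\Hom(A,-)$ is an anti-equivalence from this heart to the category of $k$-linear functors from $\cT_J$ to finite-dimensional vector spaces.
\end{lemma}

\begin{proof}
(1) By \eqref{braid}, one of the triangles \eqref{tilt} presents $\Delta_w\star\Xi_s$ as an extension of $\Delta_w$ and $\Delta_{ws}$. The other presents $\nabla_w\star\Xi_s$ as an extension of $\nabla_w$ and $\nabla_{ws}$. Now use induction and \eqref{orth}.

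(2) We use the cellular argument of \cite{AST}. Filter $L$ by closed unions of cells, adding one cell at a time. For $X,Y\in\cT_J$, part (1) gives a filtration of $\Hom(X,Y)$ with quotients $\Hom(j_w^*X,j_w^!Y)$. Both $j_w^*X$ and $j_w^!Y$ are finite sums of copies of $\eps_w[|w|]$.

The object $\Xi_{\underline w}$ is supported on the closure of $BwB$, and restricts to $\eps_w[|w|]$ on that cell. So the same filtration shows that the maps
$$
\Hom(X,\Xi_{\underline w})\to\Hom(j_w^*X,\eps_w[|w|]),\qquad
\Hom(\Xi_{\underline w},Y)\to\Hom(\eps_w[|w|],j_w^!Y)
$$
are surjective. Hence the morphisms factoring through $\Xi_{\underline w}$ span the quotient indexed by $w$. It follows that every morphism is a sum of morphisms factoring through words of length at most $d$.

Apply this to the identity of a word of length $d+1$, and convolve with identities. By induction, the identity of any word is a sum of composites $gf$ through words of length at most $d$, where $f$ and $g$ are of the required form. Composing an arbitrary morphism with these expressions on both sides proves (2).

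(3) Put $\Xi=\bigoplus_w\Xi_{\underline w}$ and $\mathcal E=\End(\Xi)$. The object $\Xi$ generates $\cD$, and by the proof of (2) every $\Xi_\bs$ is a summand of a finite sum of copies of $\Xi$. By (1), $R\Hom(-,\Xi)$ is an anti-equivalence from $\cD$ to perfect complexes of $\mathcal E$-modules.

An object $A$ is constructible if and only if every $R\Hom(A,\nabla_w)$ is finite-dimensional. This holds if and only if $R\Hom(A,\Xi)$ is finite-dimensional.

It remains to see that a finite-dimensional $\mathcal E$-module $M$ is perfect. It is perfect over the regular ring $R$. The images $D_w$ of the $\Delta_w$ are generators with derived endomorphisms $R$, and they are semiorthogonal for the Bruhat order. Take the cones of $R\Hom(D_w,M)\otimes_RD_w\to M$ successively, in an order adapted to this semiorthogonality. The result is orthogonal to every $D_w$, so it vanishes. Hence $M$ is perfect.
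\end{proof}

We call the $t$-structure in (3) the \emph{tilting $t$-structure}.

\section{Further arguments}\label{sect proofs}

\subsection{Continuity of the Galois action}
Let $\cI_n$ be the ideal of morphisms in $\cT_J$ generated by all $\id_X\star a\star\id_Y$ with $a\in\fr^n$. It is stable under convolution on both sides and under $\on{Aut}(\C)$.

\begin{prop}\label{galois}
Suppose that $\gamma\in\on{Aut}(\C)$ fixes the $N(m,b)$-th roots of unity, and that $\ell^b>n+16(d+1)$. Then $\gamma(f)-f\in\cI_n$ for every $J$ and every morphism $f$ of $\cT_J$.
\end{prop}

\begin{proof}
By Lemma~\ref{tilting}(2), it suffices to show that $\gamma(f)-f\in\fr^n\Hom(\Xi_\bs,\Xi_\bt)$ for $f:\Xi_\bs\to\Xi_\bt$ with $\bs$ and $\bt$ of length at most $d+1$. We will diagonalize the action after localization, and bound the denominators.

\emph{Valuations.} Let $Q$ be the total ring of fractions of $R$. It is a product of fields, each carrying the $\fr$-adic valuation. Let $v$ be the minimum of these valuations, and let $Q^\circ=\{v\ge0\}$. For a finitely generated $R$-module $H$, the image of $Q^\circ\otimes H$ is a lattice in $Q\otimes H$, and so defines a function $v$ on $Q\otimes H$. If $H$ is free and $h\in H$, then $v(h)\ge n$ exactly when $h\in\fr^nH$.

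In the localized category $Q\otimes_R\cD$ we have $v(gh)\ge v(g)+v(h)$. Call a $\gamma$-invariant isomorphism $\theta$ in this category a \emph{$c$-isomorphism} if $v(\theta)\ge-c$ and $v(\theta^{-1})\ge-c$.

\emph{Splitting.} The morphisms $\Delta_{\dot s}\oplus\one\to\Xi_s$ and $\Delta_{\dot s}\to\nabla_{\dot s}$ are $\gamma$-invariant, with cone $\one^s[1]$. Let $\theta$ be the convolution of either one with $\Delta_{\dot w}$ on the left. The cone of $\theta$ is killed by $w(\delta_s)$. So $\theta$ becomes invertible over $Q$, and $w(\delta_s)\theta^{-1}$ comes from $\cD$.

A coroot is primitive or twice a primitive vector. Hence $w(\delta_s)$ has valuation at most $2$ in each factor of $Q$, and $\theta$ is a $2$-isomorphism.

Since $\gamma$ fixes $\mu_\ell$, Tate twists can be ignored. By \eqref{braid}, $\Delta_{\dot w\dot s}$ is $\Delta_{\dot w}\star\Delta_{\dot s}$ if $ws>w$, and is $\Delta_{\dot w}\star\nabla_{\dot s}$ if $ws<w$. In both cases $\Delta_{\dot w}\star\Xi_s$ is $4$-isomorphic to $\Delta_{\dot w}\oplus\Delta_{\dot w\dot s}$. Convolution on the right is $R$-linear, so it preserves $c$-isomorphisms. By induction, there are $4(d+1)$-isomorphisms $\theta_\bs$ and $\theta_\bt$ from $\Xi_\bs$ and $\Xi_\bt$ to sums of objects $\Delta_{\dot w}$.

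\emph{Standard objects.} We claim that every $h\in Q\otimes\Hom(\Delta_{\dot w},\Delta_{\dot w'})$ satisfies
\begin{equation}\label{estimate}
v(\gamma h-h)\ge v(h)+\ell^b-1 .
\end{equation}
If $w\ne w'$, the Hom space is killed by $e^{w\lambda}-e^{w'\lambda}$ for every $\lambda$. So it vanishes over $Q$.

If $w=w'$, then $\dot w'=\dot w\lambda(-1)$ for some $\lambda\in\Lambda$. A compatible system of $m\ell^a$-th roots of $-1$ gives a generator $h_0$ of the free rank one module $\Hom(\Delta_{\dot w},\Delta_{\dot w'})$. As $\gamma$ fixes $\mu_{2m\ell^b}$, it multiplies $h_0$ by an element of the kernel of $\Pi\to T[m\ell^b]$. This kernel lies in $1+\fr^{\ell^b}$, because $y^{m\ell^b}-1=(y^m-1)^{\ell^b}$ in characteristic $\ell$.

For the same reason, $\gamma$ acts trivially on $R/\fr^{\ell^b}$. So it preserves each factor of $R$, and $(\gamma-1)\fr^i\subset\fr^{i+\ell^b-1}$. Thus $\gamma(a)/a-1$ has valuation at least $\ell^b-1$ for every nonzero $a$ in a factor of $R$. By multiplicativity, the same holds in the fraction field. This proves \eqref{estimate}.

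\emph{Conclusion.} The morphism $f'=\theta_\bt f\theta_\bs^{-1}$ has $v(f')\ge-8(d+1)$. Applying \eqref{estimate} to its entries, we obtain
$$
v(\gamma f-f)\ge v(\gamma f'-f')-8(d+1)\ge\ell^b-1-16(d+1)\ge n .
$$
The module $\Hom(\Xi_\bs,\Xi_\bt)$ is free, so this is what we needed.
\end{proof}

\begin{lemma}\label{central}
For $z\in R^W$ and $X\in\cT_J$, we have $z\star\id_X=\id_X\star z$.
\end{lemma}

\begin{proof}
It suffices to treat $X=\Xi_s$. The identity holds for $\Delta_s\oplus\one$, hence for $\Xi_s$ after tensoring with $Q$. The module $\End(\Xi_s)$ is torsion free.
\end{proof}

\subsection{The horocycle transform}
In setting (I) we use the classical topology freely. The nilpotent cone is an algebraic Lagrangian, so a complex with finite stalks and nilpotent singular support is algebraically constructible. We identify covectors with Lie algebra elements by left translation and the trace form of a faithful representation.

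We need the following estimate \cite[Theorem 1.16]{GS}. Let $\on{pr}:\R^a\times Y\to Y$ be the projection. Then the singular supports of $\on{pr}_!K$ and $\on{pr}_*K$ lie in the closure of the projection of $SS(K)$ to $T^*Y$.

For a Levi subgroup $L'\subset L$, let $L'^{\,reg}\subset L'$ be the open set where $\Ad(g)-1$ is invertible on $\mathfrak l/\mathfrak l'$. The next lemma is known for coefficients of characteristic zero \cite{MV,BYD}.

\begin{lemma}\label{res}
(1) Every object of $\cA(L)$ lies in $\cA_m(L)$ for some $m$.

(2) The functor $\Res$ sends $\cA_m(L)$ to $\cA_m(L')$.

(3) In setting (I), the restriction of $\Res\cF$ to $L'^{\,reg}/L'$ is canonically the pullback of $\cF$. These identifications are transitive in $L'$.
\end{lemma}

\begin{proof}
(1) In setting (II), $\hc\cF$ is equivariant under twisted conjugation by $T$. On the quotient $T$ of a cell, this action is translation through a Lang isogeny. So the cohomology sheaves are local systems with monodromy of order prime to $p$.

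In setting (I), the estimate shows that $SS(\hc\cF)$ consists of nilpotent covectors. They annihilate $\mathfrak u$, so they lie in $\mathfrak b$. Being nilpotent, they lie in $\mathfrak u$, and so annihilate $\mathfrak b$. Thus $\hc\cF$ is locally constant on the cosets $gB$. Its monodromy is finite because $k$ is a union of finite fields.

(3) Let $U_P$ be the unipotent radical of $P$. For $g\in L'^{\,reg}$, it acts simply transitively on $gU_P$ by conjugation. So $\nu$ is an isomorphism over $L'^{\,reg}/L'$, with inverse induced by $L'\subset P$.

(2) By \eqref{stalk}, $\hc\Res\cF$ is the restriction of $\hc\cF$ to $L'$. It remains to show in setting (I) that $\Res\cF$ is nilpotent and perverse.

Let $K$ be the right $U_P$-average of $\rho^*\cF$. Its singular support consists of nilpotent elements of $\mathfrak p$, and these have nilpotent image in $\mathfrak l'$. On the open set $U_P^-L'U_P$, the complex $K$ descends to $U_P^-\times L'$. The pullback of $\Res\cF$ to $L'$ is its restriction to $1\times L'$. A central cocharacter of $L'$ contracts $U_P^-$ by conjugation, so this restriction equals the $*$-pushforward to $L'$. By the estimate, $\Res\cF$ is nilpotent.

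Nilpotent covectors annihilate the center of $\mathfrak l'$. So $\Res\cF$ is isomorphic to each of its translates by the connected center of $L'$. It is perverse on $L'^{\,reg}/L'$ by (3), since this stack is \'etale over $L/L$. The central translates of $L'^{\,reg}$ cover $L'$.
\end{proof}

Write $K*_!K'=\on{mult}_!(K\boxtimes K')$. Multiplication is an affine map. By Artin's theorem, $*_!$ preserves complexes in nonnegative perverse degrees.

\begin{lemma}\label{conservative}
If $\cF\in\cA(L)$ is nonzero, then $\hc\cF\ne0$.
\end{lemma}

\begin{proof}
Put $K=\rho^*\cF[\dim L]$. Let $\on{Spr}$ be the perverse Springer sheaf on the unipotent variety of $L$. Suppose that $\hc\cF=0$. By \eqref{stalk} and equivariance, $R\Gamma_c(gU',K)=0$ for every $g$ and every conjugate $U'$ of $U$. Hence $K*_!\on{Spr}=0$.

The fundamental class of the flag variety gives a nonzero map from the skyscraper $k_1$ at the identity to $\on{Spr}$. This map need not split, but it is injective because $k_1$ is simple. Let $C$ be its cokernel. Since $K*_!C$ lies in nonnegative perverse degrees, $K$ injects into ${}^p\!H^0(K*_!\on{Spr})=0$.
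\end{proof}

We will use the following fact about finite Coxeter groups. It combines \cite[3.1.12, 3.2.7, 3.2.9]{GP} with the existence of good elements \cite[4.3.3]{GP}. Let $w_0$ be the longest element of $W_L$.

\begin{quote}
$(*)$ Any $w\in W_L$ can be moved, by successive conjugations by simple reflections that never increase the length, to an element $w'$ of one of two kinds. Either $w'$ lies in a proper standard parabolic subgroup, or some power of its lift to the positive braid monoid is left divisible by the lift of $w_0$.
\end{quote}

\begin{prop}\label{vanishing}
For $\cF\in\cA_m(L)$, the object $\hc\cF$ lies in the heart of the tilting $t$-structure.
\end{prop}

\begin{proof}
For $X\in\cD$, put $H^i(X)=\Hom^i(\hc\cF,X)=\Hom^i(\rho^*\cF,X)$. By Lemma~\ref{tilting}(1), it suffices to prove that
$$
\text{(a)}\ \ H^i(\nabla_w)=0\ \text{ for }i>0,\qquad\qquad\text{(b)}\ \ H^i(\Delta_w)=0\ \text{ for }i<0 .
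$$
Perverse estimates involving $\eps$ are applied to its finite rank subsheaves, and then passed to the colimit.

(a) Let $y=w^{-1}w_0$ and $A=\hc\cF\star\nabla_y$. Then $H^i(\nabla_w)=\Hom^i(A,\nabla_{w_0})$. The object $\nabla_y$ is left $U$-equivariant, so Lemma~\ref{torsor} gives
$$
A\simeq\rho^*\cF[2d_L+r]*_!\nabla_y .
$$
Both $\rho^*\cF[2d_L+r]$ and $\nabla_y[d_L+r]$ lie in nonnegative perverse degrees. Hence so does $A[d_L+r]$. As $\dim L=2d_L+r$, the generic stalk of $A$ lies in degrees $\ge-d_L$. But $\Hom^i(A,\nabla_{w_0})$ is dual to the cohomology of this stalk in degree $-d_L-i$. This proves (a).

(b) We use induction on the semisimple rank, and then on $|w|$. The equivariance of $\rho^*\cF$ gives $H^i(X\star Y)\simeq H^i(\sigma_*Y\star X)$. Also $\sigma_*\Delta_w\simeq\Delta_w$. So if $|sws|=|w|$, then (b) holds for $w$ if and only if it holds for $sws$.

Suppose that $w=sw's$ with $|w|=|w'|+2$. Then $H^i(\Delta_w)=H^i(\Delta_s\star\Delta_{sw'})$. By \eqref{rank one}, the object $\Delta_s\star\Delta_{sw'}$ is an extension of $\Delta_{w'}$, $\Delta_{sw'}$ and $\Delta_{sw'}[-1]$. So (b) for $w$ follows by induction.

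If $w$ lies in a proper standard parabolic subgroup, then $\Delta_w$ is in the image of $\iota$. In that case (b) follows from (b) for $\Res\cF$, by adjunction and Lemma~\ref{res}.

By $(*)$, we may now assume that the $e$-th power of the lift of $w$ is left divisible by the lift of $w_0$. Following \cite{BR2}, we show that the map $\mu_w:BwB/B\to\cX_L$ is affine, where $B$ acts by twisted conjugation. For $g\in L$ and $x\in L/B$, put $f_g(x)=g^{-1}\sigma(x)$. The pullback of $\mu_w$ to $L$ is the variety
$$
Z=\{(g,x)\in L\times L/B:\ (f_g(x),x)\text{ has relative position }w\}.
$$
Each $f_g$ preserves relative positions. So $(g,x)\mapsto(g,f_g^e(x),\dots,f_g(x),x)$ is a closed embedding of $Z$ into $L\times Z'$, where $Z'$ is the variety of chains of $e+1$ flags with successive relative positions $w$. Up to isomorphism, $Z'$ depends only on the corresponding positive braid \cite{De}. It is therefore an iterated $\mathbf A^1$-bundle over the affine variety $L/T$ of opposite pairs of flags. Hence $Z$ is affine.

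Factor $\rho$ as a $B$-torsor followed by a proper map. By Lemma~\ref{torsor}, $\rho_*\Delta_w=\mu_{w!}K[|w|]$, where $K$ has locally constant cohomology in nonnegative degrees. The stack $BwB/B$ is smooth of dimension $|w|$. By Artin's theorem, $\rho_*\Delta_w$ lies in nonnegative perverse degrees. So $H^i(\Delta_w)=\Hom^i(\cF,\rho_*\Delta_w)$ vanishes for $i<0$.
\end{proof}

\begin{lemma}\label{serre}
(1) The subcategory $\cA_m(L)\subset\cA(L)$ is a Serre subcategory. If a bounded complex $K$ has perverse cohomology in $\cA(L)$ and $\hc K\in\cH_m(L)$, then it has perverse cohomology in $\cA_m(L)$.

(2) In setting (II), $\cA_m(L)$ is the sum of the Brou\'e--Michel series of the semisimple elements of order dividing $m$.
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{res}(1), all the perverse sheaves involved lie in $\cA_{m'}(L)$ for some multiple $m'$ of $m$. Decomposing by generalized eigenvalues of the monodromy, we see that $\cH_m(L)$ is a direct factor of $\cH_{m'}(L)$. Compose $\hc$ with the projection to the complementary factor. By Proposition~\ref{vanishing} for $m'$, this composite is $t$-exact. Both assertions follow, since they concern its kernel.

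(2) By \eqref{stalk}, the stalk of $\hc V$ at $\dot w$ is, up to shift, the derived tensor product over $kL(\F_q)$ of $V$ with the cohomology of a Deligne--Lusztig variety. The monodromy acts through the corresponding finite torus. By \cite[Th\'eor\`eme 9.3]{BR1}, the generalized eigenspace of a character $\chi$ of this torus lies in the series of the semisimple class dual to $\chi$. That class has the same order as $\chi$. So if $V$ is simple, all monodromy eigenvalues of $\hc V$ have the order of the class labeling its series. Finally, $\hc V\ne0$ by Lemma~\ref{conservative}.
\end{proof}

\subsection{Twisted traces}

\begin{defn}
Let $\gamma\in\on{Aut}(\C)$. A \emph{$\gamma$-trace} on $\cT_J$ is a $k$-linear functor $M$ from $\cT_J$ to finite-dimensional vector spaces, together with isomorphisms
$$
c_{X,Y}:M(X\star Y)\to M(Y\star X)
$$
such that
$$
c\circ M(f\star g)=M(\gamma(g)\star f)\circ c,\qquad
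c_{X,Y\star Z}=c_{Z\star X,Y}\circ c_{X\star Y,Z}.
$$
The $\gamma$-traces form an abelian category $\Tr_\gamma(\cT_J)$. For $J'\subset J$ they restrict to $\cT_{J'}$.
\end{defn}

\begin{thm}\label{trace thm}
Let $\gamma=1$ in setting (I), and $\gamma=\gamma_F$ in setting (II). The functors $\cF\mapsto\Hom(\rho^*\cF,-)$ define an equivalence of diagrams of abelian categories
$$
\bigl(J\mapsto\cA_m(L_J)^{op}\bigr)\;\simeq\;\bigl(J\mapsto\Tr_\gamma(\cT_J)\bigr).
$$
\end{thm}

\begin{proof}
Let $L=L_J$. The \v Cech nerve of $\rho$ is the twisted cyclic bar construction, with $Y_{-1}=\cX_L$ and $Y_t=L^{t+1}$. We only need $t\le2$. The two faces $Y_1\to Y_0$ send $(g_0,g_1)$ to $g_0g_1$ and to $\sigma(g_1)g_0$.

In general, picture $g_0,\dots,g_t$ as the sides of a polygon. At each corner, $L\times L$ acts on the two adjacent ends of sides. The face map attached to that corner is the quotient by the diagonal $L$, which is twisted by $\sigma$ at one distinguished corner. All face maps are $L$-torsors, and the squares formed by two different corners are Cartesian.

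For $t\ge0$, let $\cC_t=\cH_m(L^{t+1})$ with its tilting $t$-structure. Let $\cC_{-1}$ consist of the bounded complexes with perverse cohomology in $\cA_m(L)$, with the perverse $t$-structure.

\emph{Step 1: the functors.} For a face $f:Y_t\to Y_{t-1}$, put $f^\sharp=\Av\circ f^*$. It is left adjoint to $f_*$. For $t=0$ we have $f^\sharp=\hc$. This is $t$-exact and conservative, by Proposition~\ref{vanishing} and Lemma~\ref{conservative}.

Let $t>0$. The category $\cC_{t-1}$ is generated by extensions by zero of rank one local systems on cells. The image of such a generator under $f^\sharp$ is equivariant, against Kummer sheaves of order dividing $m$, for translation by $T$ at one end of each side. So it lies in $\cC_t$. Also $f_*\cC_t\subset\cC_{t-1}$, because $\cD$ is closed under convolution and under $\sigma_*$.

The tilting objects on $L^{t+1}$ are the external products of objects of $\cT_J$. The functor $f_*$ takes these to external products of objects of $\cT_J$. Every such product arises in this way, by inserting $\one$. Hence $f^\sharp$ is $t$-exact and conservative.

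\emph{Step 2: base change.} Let $f',g':Y_{t+1}\to Y_t$ be the faces at two different corners $x$ and $y$. Complete them to a square $gf'=fg'$ of face maps. We claim that the natural map
\begin{equation}\label{bc}
g^\sharp f_*A\to f'_*g'^\sharp A
\end{equation}
is an isomorphism for $A\in\cC_t$.

Smooth base change gives $g^*f_*A=f'_*g'^*A$. The complex $g'^*A$ is already $U\times U$-equivariant at every corner except $y$. So we must commute $f'_*$ with $!$-averaging at $y$. The map $f'$ is equivariant for $U\times U$ at $y$, possibly through the universal homeomorphism $\sigma$. It is a $B$-torsor at the corner $x$ followed by a proper map, and $g'^*A$ is monodromic for that torsor. The claim now follows from Lemma~\ref{torsor}.

\emph{Step 3: $\rho_*$ sends $\cC_0$ to $\cC_{-1}$.} Let $A\in\cC_0$. By \eqref{bc}, $\hc\rho_*A\in\cH_m(L)$. In view of Lemma~\ref{serre}(1), we only need to check in setting (I) that $\rho_*A$ is nilpotent.

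Its pullback to $L$ is the pushforward of an $L$-equivariant complex on $L\times L/B$. By Lemma~\ref{torsor}, this complex is locally constant along the subsets $gB'\times\{B'\}$, where $B'$ runs over the Borel subgroups. So the $L$-component of any covector in its singular support annihilates a Borel subalgebra, and is nilpotent. The projection to $L$ is proper, so the pushforward is nilpotent.

\emph{Step 4: descent.} Pass to hearts. The functors $f^\sharp$ are exact and faithful. They have right adjoints $f_+=H^0f_*$, which still satisfy \eqref{bc}. The usual proof of faithfully flat descent now applies, as follows.

For any exact faithful functor $f^\sharp$ with monad $\mathsf T=f_+f^\sharp$, the diagram
\begin{equation}\label{fork}
A\to\mathsf TA\rightrightarrows\mathsf T^2A
\end{equation}
is an equalizer. Indeed, it becomes a split equalizer after applying $f^\sharp$.

A descent datum is a family $(A_0,A_1,A_2)$ of objects in the hearts, with compatible isomorphisms $f^\sharp A_{t-1}\simeq A_t$ for all faces. The evident functor $\Phi$ from $\cA_m(L)$ to descent data has the right adjoint
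$$
\Psi(A_\bullet)=\on{eq}(\rho_+A_0\rightrightarrows\rho_+f_+A_1),
$$
where $f:Y_1\to Y_0$ is a face. By base change, $\Psi\Phi\cF$ is the equalizer in \eqref{fork} for the functor $\hc$ and the object $\cF$. By base change again, $\hc\Psi(A_\bullet)$ is the equalizer in \eqref{fork} for the functor $f^\sharp$ and the object $A_0$. So the unit and the counit are isomorphisms, and $\Phi$ is an equivalence.

\emph{Step 5: descent data are traces.} By Lemma~\ref{tilting}(1) and \eqref{orth}, the Hom space between two external products of objects of $\cT_J$ is the completed tensor product of the Hom spaces of the factors. So Lemma~\ref{tilting}(3) identifies the opposite of the heart of $\cC_t$ with multilinear functors from $\cT_J^{t+1}$ to finite-dimensional vector spaces.

Under this identification, $f^\sharp$ is precomposition with $f_*$. A descent datum is therefore a functor $M$ with a natural isomorphism $M(X\star Y)\simeq M(\sigma_*Y\star X)$ satisfying the cocycle condition on $Y_2$. Since $\sigma_*$ acts on $\cT_J$ as $\gamma$, this is exactly a $\gamma$-trace.

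\emph{Step 6: restriction.} Let $P\subset L$ be the standard parabolic with Levi $L'=L_{J'}$. There are maps of augmented simplicial stacks
$$
Y_\bullet(L)\xleftarrow{\ \mu_\bullet\ }Y_\bullet(P)\xrightarrow{\ \nu_\bullet\ }Y_\bullet(L').
$$
The functors $\mu_{t*}$ commute with pushforward along faces. So do the functors $\nu_t^*$. Indeed, the $\nu_t$ are smooth, and for each face the map from $Y_t(P)$ to $Y_t(L')\times_{Y_{t-1}(L')}Y_{t-1}(P)$ is a $U_P$-torsor.

The functor $\mu_{t*}\nu_t^*$ is right adjoint to $\Res$ for $t=-1$. For $t\ge0$ it applies $\iota$ in each factor. Passing to left adjoints gives an isomorphism of traces
$$
\Hom(\rho^*\Res\cF,-)\simeq\Hom(\rho^*\cF,\iota(-)).
$$
It is built from adjunctions and base change maps. So it is compatible with composition of the correspondences, that is, transitive for $J''\subset J'\subset J$.
\end{proof}

Say that a $\gamma$-trace $M$ has \emph{level $n$} if $M(a\star\id_X)=0$ for all $a\in\fr^n$ and all $X$. This condition passes to subquotients and to restrictions.

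\begin{lemma}\label{equal}
Suppose that $\gamma$ and $\gamma'$ agree on the $N(m,b)$-th roots of unity, and that $\ell^b>n+16(d+1)$. Then the $\gamma$-traces of level $n$ are the same as the $\gamma'$-traces of level $n$.
\end{lemma}

\begin{proof}
Let $(M,c)$ be a $\gamma$-trace of level $n$. For $a\in\fr^n$ we have
$$
c\circ M(\id_X\star a\star\id_Y)=M(\gamma(a)\star\id_Y\star\id_X)\circ c=0 .
$$
So $M$ kills $\cI_n$. Proposition~\ref{galois}, applied to $\gamma^{-1}\gamma'$, shows that $\gamma(g)\star f-\gamma'(g)\star f\in\cI_n$ for all $f$ and $g$. Hence $(M,c)$ is a $\gamma'$-trace. The converse holds by symmetry.
\end{proof}

\begin{lemma}\label{center}
For $z\in R^W$, the maps $M(z\star\id_X)$ form an endomorphism of the $\gamma$-trace $M$. It is natural in $M$ and compatible with restriction. The element $z-\gamma(z)$ acts by zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{central}, the action of $z$ on $X\star Y$ can be placed on either factor. Placing it on $X$ gives $cz=zc$. Placing it on $Y$ gives $cz=\gamma(z)c$.
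\end{proof}

\subsection{Gluing}
We return to setting (I). Write $\log|t|\in\Lambda_\R$ for the logarithm of the modulus of $t\in T$. Let $D\subset\Lambda_\R$ be a convex, $W_L$-invariant open neighborhood of $0$. Let $L^D\subset L$ consist of the elements whose semisimple part is conjugate to some $t\in T$ with $\log|t|\in D$. The next lemma is the propagation statement of \cite{LN}, with a proof for our coefficients.

\begin{lemma}\label{propagation}
Restriction is an equivalence $\Perv_\cN(L/L)\to\Perv_\cN(L^D/L)$.
\end{lemma}

\begin{proof}
We construct a flow that contracts $L$ into $L^D$. Fix a closed ball $D_0\subset D$ around $0$. For $t_0\in T$, the centralizer $Z$ of $t_0$ fixes $\log|t_0|$. By Luna's slice theorem, a saturated analytic neighborhood of $t_0$ has the form $L\times^Z\Omega$, with $\Omega$ open in $Z$. So the invariant vector field $-\log|t_0|$ on $\Omega$ extends equivariantly to this neighborhood.

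Take these neighborhoods small, and patch the vector fields by a partition of unity pulled back from $T/W_L$. We obtain a smooth, conjugation-invariant real vector field $\xi$ on $L$. It is tangent to $T$, and satisfies $\xi(t)+\log|t|\in D_0$ there.

The flow $\phi_u$ of $\xi$ is complete on $T$. The set where it is defined for a given compact time interval is open, invariant and contains all semisimple elements. So that set is $L$. The flow preserves closures of conjugacy classes, and hence covers the flow on $T/W_L$. For $u\ge0$ and $t\in T$,
$$
\log|\phi_u(t)|\in e^{-u}\log|t|+(1-e^{-u})D_0 .
$$
Thus the open sets $\Omega_u=\phi_{-u}(L^D)$ increase with $u\ge0$, and their union is $L$.

The nilpotent cone $\cN\subset T^*L$ consists of the pairs $(g,\eta)$ with $\eta$ nilpotent and $\Ad(g)\eta=\eta$. The vector $\xi(g)$ is fixed by the centralizer of $g$. So it commutes with $\eta$, and therefore pairs to zero with $\eta$. In other words, the Hamiltonian of $\xi$ vanishes on $\cN$.

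This has two consequences. First, $\cN$ is a closed finite union of smooth Lagrangians, one for each nilpotent orbit, so the flow preserves $\cN$. Perversity of a constructible complex is a topological condition. Hence $\phi_{-u}^*$ is an equivalence $\Perv_\cN(\Omega_u/L)\to\Perv_\cN(L^D/L)$.

Second, nilpotent sheaves are constant along the flow \cite[Proposition 5.4.5]{KS}. So this equivalence is isomorphic to the restriction functor. Letting $u\to\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gluing}]
(1) We recall the uniformization theorem of Li and Nadler \cite[\S1.2]{LN}. For $y\in\Lambda_\R$, put $\mathbf e(y)=\exp(2\pi i\tau y)\in T$. Choose a point $x_J$ in the open face indexed by $J$. Let $St_J$ be the open star of that face in the apartment. It is cut out by the inequalities $a>0$, where $a$ runs over the affine roots with $a(x_J)>0$. So it is convex and invariant under the reflections in $J$.

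Let $L_J^{se}=L_J^D$ for $D=\{\log|\mathbf e(x_J-y)|:y\in St_J\}$. If $J'\subset J$, then $\mathbf e(x_J-x_{J'})$ is central in $L_{J'}$. Multiplication by it gives a map
$$
L_{J'}^{se}/L_{J'}\to L_J^{se}/L_J .
$$
The theorem states that there are compatible \'etale maps $L_J^{se}/L_J\to\cG_E$ which present the analytic stack $\cG_E$ as the colimit of this diagram. (In \cite{LN}, $L_J$ is embedded in the loop group and acts by twisted conjugation. Translation by $\mathbf e(x_J)$ turns that action into ordinary conjugation and gives the form stated here.)

On cotangent spaces, a chart identifies a centralizer in $\mathfrak l_J$ with the sections of the adjoint bundle. So it matches the nilpotent cones. Sheaves satisfy descent, and perversity and nilpotence are local conditions. Hence
$$
\Ch(E)\simeq\lim_J\Perv_\cN(L_J^{se}/L_J),
$$
where the limit is along pullbacks. By Lemma~\ref{propagation}, the terms of this limit are the categories $\cA^{\mathrm I}(L_J)$.

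It remains to identify the transition functors. An affine root that vanishes at $x_J$ but not at $x_{J'}$ has no zero on $St_{J'}$. So $\mathbf e(x_J-x_{J'})L_{J'}^{se}$ lies in $L_{J'}^{reg}$, with regularity taken relative to $L_J$. By Lemma~\ref{res}(3), the transition functor is $\Res$ followed by pullback along translation by $\mathbf e(x_J-x_{J'})$.

Nilpotent sheaves on $L_{J'}/L_{J'}$ are locally constant along the action of the contractible group of central $y\in\Lambda_\R$, acting through $\mathbf e$. So they are equivariant for this group in a unique way. By uniqueness, this equivariance is functorial and commutes with $\Res$. It therefore removes the translations compatibly with composition, and the diagram becomes the one defined by $\Res$.

The assertion about the generic rank holds because $\cF$ is a local system on the chart $J=\emptyset$, and $\cG_E$ is irreducible.

(2) The idempotents of the groups $P_x^+$, for vertices $x$ of the building, form a consistent system in the sense of \cite{MS}. Lanard's theorem \cite{La} applies over any ring in which $p$ is invertible. It says that taking invariants is an equivalence from $\Rep(G(F))$ to the category of $G(F)$-equivariant coefficient systems $(V_\omega)$ on the building such that $V_\omega\to V_x$ is an isomorphism onto the $P_\omega^+$-invariants for every vertex $x$ of every facet $\omega$.

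As $G$ is simply connected, the closed alcove is a strict fundamental domain, and the stabilizer of the face $J$ is $P_J$. So these coefficient systems are exactly the objects of the stated limit.

If all the spaces $V^{P_J^+}$ are finite-dimensional, then $V$ has finite length. The converse holds because irreducible representations are admissible \cite[II.2.8]{V}.
\end{proof}

\subsection{Proofs of the main statements}
Put $\cK_\gamma=\lim_J\Tr_\gamma(\cT_J)$. By Proposition~\ref{gluing} and Theorem~\ref{trace thm}, $\cK_1^{op}$ is equivalent to $\Ch_m(E)$. Likewise, $\cK_{\gamma_F}^{op}$ is equivalent to the category of objects of finite length in $\Rep_m(G(F))$. An object of $\cK_\gamma$ has level $n$ if all its components do.

\begin{proof}[Proof of Theorems~\ref{main thm} and \ref{intro A}]
Let $\gamma$ be $1$ or $\gamma_F$, and put $\mathfrak n=\fr\cap R^W$. By Lemma~\ref{center}, $R^W$ acts on every object of $\cK_\gamma$. The elements of $\mathfrak n$ act nilpotently on each finite-dimensional space $M(X)$, so they kill simple objects. Hence $\mathfrak n^j$ kills every object of Loewy length at most $j$.

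Since $G$ is simply connected, $\fr$ is generated by the $r$ elements $x=e^{m\alpha^\vee}-1$, with $\alpha$ a simple root of $G$. The $W$-orbit of such an $x$ has at most $2d$ elements. So $x$ is a root of a monic polynomial of degree at most $2d$ whose other coefficients lie in $\mathfrak n$. It follows that $x^{2d}\in\mathfrak nR$, and hence $\fr^{2dr}\subset\mathfrak nR$.

Thus objects of Loewy length at most $j$ have level $n=2drj$. By hypothesis, $\gamma_F$ fixes the $N(m,b)$-th roots of unity, and $\ell^b>n+16(d+1)$. By Lemma~\ref{equal}, the subcategories of level $n$ in $\cK_1$ and $\cK_{\gamma_F}$ are equal. They are closed under subquotients, so Loewy length and exactness can be computed inside them. This proves (1).

For (2), the objects $\cF_J$ and $V^{P_J^+}$ correspond to the same trace of level $n$ on $\cT_J$. So they have the same length. For $J=\emptyset$, simple objects have rank one in both settings, and Proposition~\ref{gluing}(1) gives the last assertion.
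\end{proof}

\begin{proof}[Proof of Corollary~\ref{main cor}]
Part (1) is the case $j=2$, since $\Ch_m(E)$ and $\Rep_m(G(F))$ are closed under extensions. For (2), a finite collection of objects lies in $\Ch_m(E)^{\le j}$ for some $m$ and $j$, by Lemma~\ref{res}(1). Choose $b$ as in Theorem~\ref{main thm}. By Dirichlet's theorem, there are infinitely many primes $p\equiv1\bmod N(m,b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro B}]
For $\gamma\in\on{Aut}(\C)$, let $\mathfrak a_\gamma\subset R$ be the ideal generated by the elements $z-\gamma(z)$ with $z\in R^W$. By Lemma~\ref{center}, it kills every $\gamma$-trace.

Take $\gamma=\gamma_F$. We claim that $\fr^n\subset\mathfrak a_\gamma$ for some $n$. For $y\in\Pi$, the polynomials $\prod_w(t-wy)$ and $\prod_w(t-wy^q)$ agree modulo $\mathfrak a_\gamma$. So in any integral domain quotient of $R/\mathfrak a_\gamma$, the $q$-th power map sends the image of the finite set $Wy$ to itself. Hence $y$ becomes a root of unity, and so lies in $k$. Therefore every prime containing $\mathfrak a_\gamma$ is maximal, which proves the claim.

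Choose $b$ with $\ell^b>n+16(d+1)$. Let $q'\equiv q\bmod N(m,b)$, and put $\gamma'=\gamma_{F'}$. Then $\gamma$ and $\gamma'$ agree on the $N(m,b)$-th roots of unity, and so they agree on $R/\fr^{n+1}$. Thus $\fr^n\subset\mathfrak a_{\gamma'}+\fr^{n+1}$. By Nakayama's lemma, $\fr^n\subset\mathfrak a_{\gamma'}$.

So all $\gamma$-traces and all $\gamma'$-traces have level $n$. By Lemma~\ref{equal}, $\Tr_\gamma(\cT_J)=\Tr_{\gamma'}(\cT_J)$ for every $J$. By Theorem~\ref{trace thm}, the diagrams $J\mapsto\cA_m^{\mathrm{II}}(L_J)$ for $q$ and for $q'$ are equivalent. Pass to ind-objects, take the limit, and apply Proposition~\ref{gluing}(2).
\end{proof}

\end{document}
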